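\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\va}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE C\`adl\`ag curves of SLE driven by\\[4pt] arbitrary L\'evy processes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

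\begin{abstract}
We prove that the Loewner evolution driven by any L\'evy process is almost surely generated by a c\`adl\`ag curve, and that its conformal maps extend continuously to the boundary at all times. There is no condition on the L\'evy measure or on the diffusivity $\kappa$. The critical value $\kappa=8$ is treated by stochastic calculus alone. This gives a new proof of the existence of the SLE$_8$ curve, with the sharp exponent $1/4$ in its modulus of continuity. We also show that the hulls are trees when $\kappa<4$, and that this can fail when $\kappa=4$. Together these results settle a conjecture of Guan and Winkel.
\end{abstract}

\section{Introduction}

Let $\bH$ be the upper half plane and let $(U_t)_{t\ge0}$ be a real c\`adl\`ag function with $U_0=0$. For $z\in\bH$, the Loewner equation
\begin{equation}\label{leq}
\partial_tg_t(z)=\frac{2}{g_t(z)-U_t},\qquad g_0(z)=z,
\end{equation}
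has a unique absolutely continuous solution up to the time $\zeta(z)\in(0,\infty]$ at which its imaginary part reaches zero. The map $g_t$ is conformal from $H_t=\{z\in\bH:\zeta(z)>t\}$ onto $\bH$, and the sets $K_t=\bH\setminus H_t$ are called the hulls. Write $f_t=g_t^{-1}$, $\hat f_t(w)=f_t(U_t+w)$ and
\begin{equation}\label{curve}
\gamma(t)=\lim_{y\downarrow0}\hat f_t(iy)
\end{equation}
when the limit exists. We denote by $\gamma[0,t]$ the closure of $\{\gamma(s):s\le t\}$.

If $U=\sqrt\kappa B$ for a Brownian motion $B$, this is Schramm's SLE$_\kappa$, and the hulls are generated by the continuous curve $\gamma$. Rohde and Schramm \cite{RS} proved this for $\kappa\ne8$ by derivative estimates. For $\kappa=8$ it was obtained by Lawler, Schramm and Werner \cite{LSW} from the uniform spanning tree, and later from couplings with the Gaussian free field; see Ambrosio and Miller \cite{AM} and Kavvadias, Miller and Schoug \cite{KMS}.

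In this paper $U$ is a L\'evy process with Gaussian part $\sqrt\kappa B$, $\kappa\geq0$, and L\'evy measure $\nu$. Its jumps make the hulls branch. Guan and Winkel \cite[Conjecture 1]{GW} conjectured the following for every L\'evy process.
\begin{itemize}
\item If $\kappa>4$, the hulls are generated by a left-continuous function.
\item If $\kappa\le4$, they are traced by an injective left-continuous function with values in $\bH$, and $K_t\cup\R$ is a \emph{tree}: any two of its points are joined in it by a unique arc.
\end{itemize}
Guan \cite{G} obtained a c\`adl\`ag generating curve, and the continuous extension of $f_t$, for the sum of $\sqrt\kappa B$ and a symmetric stable process with $\kappa\notin\{0,4,8\}$, and asked about $\kappa=4,8$. Chen and Rohde \cite{CR} treated symmetric stable processes. The strongest result known to us is that of Peltola and Schreuder \cite{PS}. It covers $\kappa>8$ with any $\nu$, and $\kappa<8$ when $\int_{x-r}^{x+r}v^2\nu(dv)\le Cr^c$ near the origin. The case $\kappa=8$ is left open there. We remove all of these restrictions.

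\begin{theorem}\label{main}
Let $U$ be any L\'evy process. Then the following hold almost surely.
\begin{enumerate}
\item[(1)] For every $t\geq0$, the map $f_t$ extends continuously to $\overline\bH$.
\item[(2)] The function $\gamma$ is c\`adl\`ag, and $\gamma(t-)=f_t(U_{t-})$ for $t>0$.
\item[(3)] For every $t\geq0$, $H_t$ is the unbounded component of $\bH\setminus\gamma[0,t]$, and also of $\bH\setminus\{\gamma(s-):0<s\le t\}$.
\item[(4)] For all $T,\epsilon>0$ there is a random constant $C$ such that, for $0<y\le1$,
\[
\sup_{t\le T}|\hat f_t(iy)-\gamma(t)|\le
\begin{cases}Cy^{\alpha},&\kappa\ne8,\\ C(\log(2/y))^{-1/4+\epsilon},&\kappa=8,\end{cases}
\]
where $\alpha>0$ depends only on $\kappa$.
\end{enumerate}
\end{theorem}

The exponent $1/4$ cannot be increased (Remark \ref{sharp}). Our second theorem describes the hulls.

\begin{theorem}\label{shape}
\begin{enumerate}
\item[(1)] Let $\kappa<4$. Almost surely, $t\mapsto\gamma(t-)$ is an injective map from $(0,\infty)$ into $\bH$, and for all $t$ we have $K_t=\{\gamma(s-):0<s\le t\}$ and $K_t\cup\R$ is a tree.
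\item[(2)] There is a symmetric L\'evy process with $\kappa=4$ for which, with positive probability, some $K_t$ has an interior point. In that case $K_t\cup\R$ is not a tree.
\item[(3)] Let $\kappa\ge8$. Almost surely, $K_t=\gamma[0,t]\cap\bH$ for all $t$.
\end{enumerate}
\end{theorem}

Thus the conjecture of \cite{GW} is true for every $\kappa\neq4$. At $\kappa=4$ the generating curve exists, but the tree property is false in general. We do not determine which L\'evy measures give trees at $\kappa=4$.

We now describe the method. Set
\[
\rho_t(w)=\im w\,|f_t'(w)|,\qquad w\in\bH .
\]
The image under $f_t$ of the segment $(x,x+iy]$ is a hyperbolic geodesic of Euclidean length $\int_0^y\rho_t(x+is)\,ds/s$. For $\kappa\ne8$, $\rho_t(U_t+is)$ decays like a power of $s$. We prove this at fixed times by perturbing the backward martingale of \cite{RS}, as in \cite{G,PS}. A stopping time argument then makes the bound uniform in time, without any regularity of $\nu$.

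For $\kappa=8$ the uniform decay is only $(\log(1/s))^{-1/4+o(1)}$, which is not integrable against $ds/s$. We show instead that, on every vertical line, the set where $\rho_t\ge r$ has logarithmic measure $O(r^{-\epsilon})$. An analogous phenomenon is known for branching random walks in the boundary case; see A\"id\'ekon, Hu and Shi \cite{AHS}. The main tool is a Lyapunov functional that integrates a small power of $|f_t'|$ along a ray close to the real axis. Its kernel comes from
\[
\frac{g_t'(\xi)}{g_t(\xi)-g_t(x)}\Big(\frac{g_t(x)-U_t}{g_t(\xi)-U_t}\Big)^{1/2},\qquad 0<x<\xi,
\]
which is one of the SLE$_8$ local martingales of Schramm and Wilson \cite{SW}. We follow the forward flow from a grid of points, an idea used in \cite{Y,MSY,PS}. The estimate on vertical lines holds for every $\kappa$ and yields the continuous extension of $f_t$ directly, so we need no deterministic criterion for local connectedness such as those in \cite{PS,PS2}. No earlier existence theorem for $\gamma$ is used.

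Next we fix notation. It suffices to prove the almost sure statements on a bounded interval $[0,T]$. There, with probability close to one, $U$ agrees with the L\'evy process obtained by deleting its jumps larger than a large constant. So we assume that $\nu$ is supported in $[-M_0,M_0]$, and put $\mu=\bE U_1$. The generator of $-U$ is $\frac\kappa2\partial_X^2+\cJ$, where
\[
\cJ G(X)=-\mu G'(X)+\int\big(G(X-v)-G(X)+vG'(X)\big)\nu(dv).
\]
For $\ell>0$ define
\[
\va(\ell)=|\mu|\ell+\int v^2\min\{1,\sqrt{\ell/|v|}\}\,\nu(dv),\qquad
\beta(\ell)=\frac1\ell\Big(|\mu|+\int_{|v|>\ell/2}|v|\,\nu(dv)\Big).
\]
Then $\va(\ell)\le C(1+\ell)$, and $\va(\ell)\to0$ as $\ell\to0$. Constants $C,c>0$ may depend on the law of $U$, on $T$ and on fixed parameters. Random constants are written $C(\omega)$. We put $\langle\eta\rangle=\max\{\eta,1/\eta\}$.

Let $d$ be the distance of the hyperbolic metric $|dw|/\im w$. We use the following standard facts (see \cite{Law,Pom}):
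\begin{gather}
|f_t''(w)/f_t'(w)|\le3/\im w,\qquad \tfrac12\rho_t(w)\le\dist(f_t(w),\partial H_t)\le2\rho_t(w),\label{koebe}\\
\partial_tf_t(w)=-\frac{2f_t'(w)}{w-U_t},\qquad \rho_t(w)\le\im f_t(w)\le\im w+2\sqrt t.\label{pde}
\end{gather}
In particular $\log f_t'$ is $3$-Lipschitz and $\log\rho_t$ is $4$-Lipschitz for $d$, and $|\partial_t\log f_t'(w)|\le8/(\im w)^2$. Also, if $t-s\le r^2$ and $|U_u-x|\le r$ for $s\le u<t$, then
\begin{equation}\label{move}
|g_t(z)-g_s(z)|\le6r\ \ (z\in H_t),\qquad |g_s(z)-x|\le4r\ \ (z\in H_s\setminus H_t).
\end{equation}
Indeed, outside the disc $B(x,2r)$ the flow has speed at most $2/r$, so it travels at most $2r$ there.

For $z\in\bH$ and $t<\zeta(z)$ write
\[
g_t(z)=x_t+iY_t,\quad X_t=x_t-U_t,\quad Z_t=X_t+iY_t,\quad S_t=\frac{Y_t}{|Z_t|},\quad \Upsilon_t=\rho_t(g_t(z)).
\]
Then $\Upsilon_0=\im z$, and (\ref{leq}) gives
\begin{equation}\label{flow}
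dX=\frac{2X}{|Z|^2}dt-dU,\qquad d\log Y=-\frac{2\,dt}{|Z|^2},\qquad d\log\Upsilon=-\frac{4S^2\,dt}{|Z|^2}.
\end{equation}

The paper is organized as follows. Section 2 contains the derivative estimates for $\kappa\ne8$, and Section 3 two lemmas on the forward flow. The Lyapunov functional for $\kappa=8$ is constructed in Section 4. Theorem \ref{main} and Theorem \ref{shape}(3) are proved in Section 5, and the rest of Theorem \ref{shape} in Section 6.

\section{Derivative estimates for $\kappa\neq8$}

\begin{lemma}\label{jump}
Let $0<a\le3/2$ and $Z=X+iY\in\bH$. With $\cJ$ acting on $X$,
\[
\big|\cJ|Z|^a\big|\le C\va(|Z|)|Z|^{a-2}.
\]
The same holds for the operator associated with $-U$ in place of $U$.
\end{lemma}

\begin{proof}
The term with $\mu$ is at most $a|\mu||Z|^{a-1}$. For $|v|\le|Z|/2$ the integrand is at most $Cv^2|Z|^{a-2}$, by Taylor's formula. For $|v|>|Z|/2$, each of its three terms is at most $C|Z|^a(|v|/|Z|)^{3/2}=Cv^2\sqrt{|Z|/|v|}\,|Z|^{a-2}$.
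\end{proof}

The exponents in the next lemma are those of \cite{RS}.

\begin{lemma}\label{back}
Let $0<b\le3/4$, $a=2b+\kappa b(1-b)/2$ and $\lambda<\lambda_0:=4b+\kappa b(1-2b)/2$. For $t\le T+1$ and $w\in\bH$ put $\eta=\im\hat f_t(w)$ and $\psi=\rho_t(U_t+w)/\eta\in(0,1]$. Then
\[
\bE[\psi^a\eta^\lambda]\le C|w|^{2b}(\im w)^{\lambda-2b}.
\]
\end{lemma}

\begin{proof}
Almost surely $U_t=U_{t-}$. The process $\tilde U_s=U_{t-}-U_{(t-s)-}$, $0\le s\le t$, has the law of $U$ on $[0,t]$ (here $U_{0-}=0$). Put
\[
\tilde Z_s=g_{t-s}(\hat f_t(w))-U_{(t-s)-},\qquad \tilde Y_s=\im\tilde Z_s,\qquad \psi_s=\exp\Big(-\int_0^s\frac{4\tilde Y_u^2}{|\tilde Z_u|^4}du\Big).
\]
Then $\tilde Z_0=w$ and $d\tilde Z=-2ds/\tilde Z+d\tilde U$. By (\ref{flow}), $\tilde Y_t=\eta$ and $\psi_t=\psi$. Let $V_s=\psi_s^a|\tilde Z_s|^{2b}\tilde Y_s^{\lambda-2b}$. By It\^o's formula and Lemma \ref{jump}, the drift of $V$ is
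\[
\frac{V}{|\tilde Z|^2}\Big(2(\lambda-\lambda_0)+\big(8b+2\kappa b(1-b)-4a\big)\frac{\tilde Y^2}{|\tilde Z|^2}+O(\va(|\tilde Z|))\Big).
\]
The middle coefficient is zero. So the drift is negative when $|\tilde Z|$ is small, and at most $CV$ otherwise. Hence $e^{-Cs}V_s$ is a positive supermartingale. Finally, $V_t\ge\psi^a\eta^\lambda$.
\end{proof}

\begin{proposition}\label{tip}
Let $\kappa\ne8$. There is $\alpha=\alpha(\kappa)\in(0,1)$ such that almost surely $\rho_t(U_t+iy)\le C(\omega)y^\alpha$ for all $t\le T$ and $0<y\le1$.
\end{proposition}

\begin{proof}
We have $\lambda_0-2=(2b-1)(2-\kappa b/2)$. This is positive for $b$ slightly above $1/2$ if $\kappa<8$, and for $b$ slightly below $1/2$ if $\kappa>8$. Fix such a $b$, fix $\lambda\in(2,\lambda_0)$, and let $m=\max\{a,\lambda\}$. For $w=iy$ we have $\psi\le1$ and $\eta\le C$, so Lemma \ref{back} gives
\[
\bE\,\rho_t(U_t+iy)^m\le Cy^\lambda,\qquad t\le T+1.
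\]
Fix $0<\alpha<(\lambda-2)/m$ and let $\tau=\inf\{t:\rho_t(U_t+iy)>y^\alpha\}$. By the strong Markov property and Doob's inequality, on $\{\tau\le T\}$ we have $\sup_{s\le y^2}|U_{\tau+s}-U_\tau|\le Cy$ with conditional probability at least $1/2$. In that case the bounds following (\ref{pde}) give $\rho_t(U_t+iy)\ge cy^\alpha$ for all $t\in[\tau,\tau+y^2]$. Therefore
\[
y^{2+\alpha m}\,\bP\{\tau\le T\}\le C\,\bE\int_0^{T+1}\rho_t(U_t+iy)^m\,dt\le Cy^\lambda .
\]
The Borel--Cantelli lemma proves the claim for dyadic $y$. The Lipschitz property of $\log\rho_t$ extends it to all $y$.
\end{proof}

\section{Estimates for the forward flow}

Fix $M\ge1$. In this section and the next, $z\in\bH$, $|z|\le M$, and constants do not depend on $z$. Let
\[
\sigma=\sigma(z)=T\wedge\zeta(z)\wedge\inf\{t:|Z_t|>M\},\qquad \Lambda_t=\int_0^t\beta(|Z_s|)\,ds .
\]
The Markov process $Z$ has generator $\cL=\cL_0+\cJ$, where
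\[
\cL_0=\frac{2X}{|Z|^2}\partial_X-\frac{2Y}{|Z|^2}\partial_Y+\frac\kappa2\partial_X^2 .
\]
We always apply It\^o's formula up to the minimum of $\sigma$ and the first time that $Y\le1/j$, and then let $j\to\infty$. Up to and including this time, $|Z|\le M+M_0$. We also use Kac's moment inequality, which follows from the Markov property by expanding the $n$th power: for $G\ge0$,
\begin{equation}\label{kac}
\sup_z\bE\Big(\int_0^\sigma G(Z_t)dt\Big)^n\le n!\,\Big(\sup_z\bE\int_0^\sigma G(Z_t)dt\Big)^n .
\end{equation}

\begin{lemma}\label{occ}
(1) Let $0<a\le1$ and suppose that $m_a:=a(2+\kappa(a-1)/2)\ne0$. Then $\sup_z\bE(\int_0^\sigma|Z_t|^{a-2}dt)^n<\infty$ for every $n$.

(2) If $\kappa\ge8$, then $\sup_z\bE\exp(n\Lambda_\sigma)<\infty$ for every $n$.
\end{lemma}

\begin{proof}
A calculation gives $\cL_0|Z|^a=(m_a+O(S^2))|Z|^{a-2}$ and $\cL Y^a=-2aS^a|Z|^{a-2}$. Let $\Phi=-\sgn(m_a)|Z|^a+C_1Y^a$ with $C_1$ large. Since $S^2\le S^a$, Lemma \ref{jump} provides $\ell_0>0$ such that
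\begin{equation}\label{phi}
\cL\Phi\le-\tfrac12|m_a||Z|^{a-2}\qquad\text{for }|Z|\le\ell_0 .
\end{equation}
For $\ell_0\le|Z|\le M$, $\cL\Phi$ is bounded. As $\Phi(Z_t)$ is bounded, It\^o's formula gives (1) for $n=1$, and (\ref{kac}) gives it for all $n$.

For (2) take $a=1/4$. Then $m_a<0$ and $|Z|^a\le\Phi\le(1+C_1)|Z|^a$. Let $F$ be smooth, concave and nondecreasing, with $F(s)=s$ for $s\le1+C_1$ and $F$ constant for $s\ge2+C_1$. Put $\Phi_\ell=\ell^aF(\Phi/\ell^a)$. By concavity, $\cL\Phi_\ell\le F'(\Phi/\ell^a)\cL\Phi$. So for small $\ell$, (\ref{phi}) gives $\cL\Phi_\ell\le-c|Z|^{a-2}1_{\{|Z|\le\ell\}}$ everywhere. Since $0\le\Phi_\ell\le C\ell^a$,
\[
\bE\int_0^\sigma\frac{1_{\{|Z_t|\le\ell\}}}{|Z_t|}dt\le\ell^{1-a}\,\bE\int_0^\sigma|Z_t|^{a-2}1_{\{|Z_t|\le\ell\}}dt\le C\ell .
\]
By Fubini's theorem,
\[
\bE\int_0^\sigma\beta(|Z_t|)1_{\{|Z_t|\le\ell\}}dt\le C\Big(|\mu|\ell+\int|v|\min\{2|v|,\ell\}\,\nu(dv)\Big).
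\]
The right side tends to zero with $\ell$. Choose $\ell$ so that it is at most $1/(2n)$. By (\ref{kac}), this part of $n\Lambda_\sigma$ has exponential moment at most $2$. The remaining part is at most $nT\beta(\ell)$.
\end{proof}

\begin{lemma}\label{log}
Let $\kappa\ge8$ and $r,\theta\in(0,1]$. Then
\[
\bP\{\text{there is }t<\sigma\text{ with }\Upsilon_t>r\text{ and }Y_t\le re^{-1/\theta^2}\}\le C\theta\log(2M/r).
\]
\end{lemma}

\begin{proof}
We may assume that $\im z>r$. We have
\[
\cL_0\log\frac{|Z|}Y=\frac{4-\kappa/2+(\kappa-4)S^2}{|Z|^2},\qquad \cJ\log|Z|\le\frac{CS^2}{|Z|^2}+2\beta(|Z|).
\]
For the second formula, use $\partial_\xi^2\log|\xi+iY|\le Y^2/|\xi+iY|^4$ when $|v|\le|Z|/2$, and bound the integrand by $2|v|/|Z|$ otherwise. So, by (\ref{flow}), for a large constant $C_2$ the process
\[
\Xi_t=\log(|Z_t|/Y_t)+C_2\log(\Upsilon_t/r)
\]
has drift at most $-4S^2|Z|^{-2}+2\beta(|Z|)$. The quadratic variation of its continuous martingale part grows at rate $\kappa(1-S^2)|Z|^{-2}$.

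Let $\tau$ be the minimum of $\sigma$ and the first time that $\Upsilon_t\le r$ or $Y_t\le Y_0e^{-1/\theta^2}$. Up to $\tau$ we have $\Xi\ge0$, so $G_t=e^{-\theta\Xi_t}(Y_t/Y_0)^{2\theta^2}$ lies in $[0,1]$. By It\^o's formula and the convexity of the exponential, the drift of $G$ is at least
\[
G\,\frac{4\theta S^2+4\theta^2(1-S^2)-4\theta^2}{|Z|^2}-2\theta G\beta(|Z|)\ge-2\theta\beta(|Z|).
\]
Hence $\bE[1-G_\tau]\le\theta\Xi_0+2\theta\bE\Lambda_\sigma\le C\theta\log(2M/r)$, by Lemma \ref{occ}(2). On the event in the statement, $G_\tau\le e^{-2}$.
\end{proof}

\section{Hyperbolic geodesics and the case $\kappa=8$}

The geodesic of $H_t$ from $z$ to $\infty$ is $\{f_t(x_t+iy):y\ge Y_t\}$. For $0<p\le1/8$ and $t<\sigma$ define
\[
L_t=\int_{Y_t}^M\rho_t(x_t+iy)^p\,\frac{dy}y,\qquad R_t=\rho_t(x_t+i|Z_t|),\qquad A_t=\int_0^t\frac{R_s^p}{|Z_s|^2}\,ds .
\]
By (\ref{pde}), $R_t\le C$. Put $h_t(u)=f_t(x_t+u)$. Again by (\ref{pde}),
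\begin{equation}\label{h}
\partial_t\log h_t'=b_t\frac{h_t''}{h_t'}+b_t',\qquad\text{where}\quad b_t(u)=\frac{2X_t}{|Z_t|^2}-\frac2{X_t+u}.
\end{equation}
We often omit the subscript $t$. The first lemma is deterministic.

\begin{lemma}\label{LA}
For $t<\sigma$ we have $L_t\le C(1+A_t)$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_t(x_t+iy)=y|h'(iy)|$. Taking real parts in (\ref{h}) at $u=iy$ gives
\[
\partial_t\log\rho=\frac{2y}{X^2+y^2}\,\partial_y\log\rho+\frac{2X(y^2-Y^2)}{|Z|^2(X^2+y^2)}\re\frac{h''}{h'}-\frac{4y^2}{(X^2+y^2)^2}.
\]
Drop the last term, bound the second by (\ref{koebe}), multiply by $p\rho^p/y$ and integrate the first term by parts. The boundary term at $y=Y$ cancels the contribution of the moving endpoint. The boundary term at $y=M$ is bounded. Thus
\[
\frac{dL}{dt}\le C+\int_Y^M\rho^p\Big(\frac{4y^2}{(X^2+y^2)^2}+\frac{6p|X|y}{|Z|^2(X^2+y^2)}\Big)\frac{dy}y .
\]
For $y\ge Y$ the bracket is at most $C|Z|^{-2}\langle y/|Z|\rangle^{-1}$, while $\rho^p\le R^p\langle y/|Z|\rangle^{1/2}$. So $dL/dt\le C+CR^p|Z|^{-2}$. Finally, $L_0\le M^p/p$.
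\end{proof}

The next proposition is the main estimate of the paper.

\begin{proposition}\label{key}
Let $\kappa=8$. There is $p_0>0$ such that $\sup_z\bE A_\sigma^n<\infty$ for all $0<p\le p_0$ and all $n$.
\end{proposition}

\begin{proof}
\emph{Step 1: the functional.} Let $\varphi\in(0,\pi/4)$ be an angle to be chosen, and let $p\le p_0:=(\sin\varphi)/32$. Put $e_+=e^{i\varphi}$, $e_-=-e^{-i\varphi}$ and
\[
P_t^\pm(s)=|s\,h_t'(se_\pm)|^p,\qquad k(\eta)=|1+\eta e^{i\varphi}|^{-1/2}.
\]
Fix a smooth function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For $\xi\in\R$ define
\begin{equation}\label{Psi}
\Psi_t(\xi)=\chi\Big(\frac{|\xi|}{Y_t}\Big)\int_{Y_t}^\infty P_t^{\,\sgn\xi}(s)\,k\Big(\frac s{|\xi|}\Big)\frac{ds}s\ \ge0,
\end{equation}
with $\Psi_t(0)=0$. We shall evaluate it at $\xi=X_t$, so that the ray points away from $U_t$.

Let $D$ denote $s\partial_s$, or $\eta\partial_\eta$ on functions of $\eta$. By (\ref{koebe}), $|D\log P^\pm|\le4p/\sin\varphi\le1/8$. Hence
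\begin{equation}\label{P}
P^\pm(s)\le\langle s/s'\rangle^{1/8}P^\pm(s'),\qquad P^\pm(s)\asymp\rho_t(x_t+is)^p,
\end{equation}
where the constants in the second relation depend on $\varphi$. With $w=\eta e^{i\varphi}$ we have $Dk=-\frac12k\re\frac w{1+w}$. It follows that $k\le\min\{1,\eta^{-1/2}\}$ and $|Dk|+|D^2k|\le C\langle\eta\rangle^{-1/2}$.

If $|\xi-X|\le|Z|/2$ and $|\xi|\geq Y$, then $|\xi|\asymp|Z|$. So for $t<\sigma$,
\begin{equation}\label{der}
|\Psi_t'(\xi)|\le\frac{CR^p}{|Z|},\qquad|\Psi_t''(\xi)|\le\frac{CR^p}{|Z|^2}\qquad\text{if }|\xi-X|\le|Z|/2 .
\end{equation}
Splitting the integral at $s=M$, and using (\ref{pde}) and Lemma \ref{LA}, we also get
\begin{equation}\label{glob}
\Psi_t(\xi)\le C(1+L_t)\le C(1+A_t)\qquad\text{if }|\xi|\le M+M_0 .
\end{equation}

After the substitution $s=Y_ts'$, the integrand of $\Psi_t(X_t)$ is a sum of two products, each of an absolutely continuous adapted process and a smooth function of $X_t/Y_t$. While $Y\ge1/j$ and $|Z|\le M+M_0$, this integrand and the derivatives that enter It\^o's formula are $O(s'^{-3/8})$. By It\^o's formula and Fubini's theorem, $\Psi_t(X_t)$ is therefore a semimartingale with drift $\cD_t+\cJ\Psi_t(X_t)$, where
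\[
\cD_t=\Big(\partial_t\Psi_t+\frac{2X}{|Z|^2}\Psi_t'+4\Psi_t''\Big)(X_t).
\]

\emph{Step 2: the drift when $|X|/Y$ is large.} By reflection we may assume that $X>2Y$. Write $P=P^+$, $u=se^{i\varphi}$, $\eta=s/X$, $w=u/X$ and
\[
\vartheta(s)=\arg h'(se^{i\varphi})-\arg h'(Xe^{i\varphi}),\qquad \delta=\frac2X-\frac{2X}{|Z|^2}\in\Big[0,\frac{2Y^2}{X^3}\Big].
\]
In this step, the constants $c_0$, $C_0$ and those in $O(\cdot)$ are absolute. We have
\[
b(u)=\frac{2u}{X^2(1+w)}-\delta,\qquad b'(u)=\frac2{X^2(1+w)^2},\qquad u\frac{h''}{h'}=\frac1pD\log P-1+iD\vartheta .
\]
Therefore (\ref{h}) gives
\begin{equation}\label{dP}
X^2\partial_tP=\re\Big(\frac2{1+w}\Big)DP+pP\Big(\frac{2\eta\sin\varphi}{|1+w|^2}D\vartheta-\re\frac{2w}{(1+w)^2}\Big)-p\delta X^2P\re\frac{h''}{h'} .
\end{equation}
On the other hand,
\begin{equation}\label{dk}
X^2\Big(\frac2X\partial_X+4\partial_X^2\Big)k\Big(\frac sX\Big)=DJ,\qquad J:=2k+4Dk=k\re\frac2{1+w}.
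\end{equation}
The last identity is where $\kappa=8$ and the choice of $k$ are used. It shows that the first term of (\ref{dP}) combines with (\ref{dk}) into an exact derivative:
\[
\int_Y^\infty(J\,DP+P\,DJ)\frac{ds}s=-P(Y)J(Y/X).
\]
The moving endpoint in (\ref{Psi}) contributes $2X^2|Z|^{-2}P(Y)k(Y/X)$ to $X^2\cD$. The sum of these two quantities is $O(P(Y)Y/X)$. The last term of (\ref{dP}) also contributes $O(P(Y)Y/X)$, because $p|h''/h'|\le1/s$. The remaining error term $-\delta X^2\Psi'(X)$ is $O(P(X)Y^2/X^2)$. Using (\ref{P}), we obtain
\begin{equation}\label{drift}
X^2\cD=p(I_1-I_2)+O\big(P(X)(Y/X)^{7/8}\big),
\end{equation}
where, with $k_1(\eta)=2\eta|1+w|^{-5/2}$,
\[
I_1=\sin\varphi\int_Y^\infty Pk_1\,D\vartheta\,\frac{ds}s,\qquad I_2=\int_Y^\infty Pk\,\re\frac{2w}{(1+w)^2}\,\frac{ds}s .
\]

Since $w/(1+w)^2=(w+2+1/w)^{-1}$ and $\re w>0$, the integrand of $I_2$ is positive. Restricting to $1\le\eta\le2$ gives $I_2\ge c_0P(X)$.

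For $I_1$, join $se^{i\varphi}$ to $Xe^{i\varphi}$ by two circular arcs and a segment of the imaginary axis. As $\log h'$ is $3$-Lipschitz for $d$,
\[
|\vartheta(s)|\le3|\log\eta|+6\log\cot(\varphi/2).
\]
Moreover $Pk_1\le2P(X)\langle\eta\rangle^{-7/8}$ and $|D(Pk_1)|\le4Pk_1$. Integration by parts now gives $|I_1|\le C_0\varphi\log(1/\varphi)P(X)$.

Fix $\varphi$ so small that $C_0\varphi\log(1/\varphi)\le c_0/2$. By (\ref{drift}) and (\ref{P}) there are $\Theta>2$ and $c_1>0$, depending on $p$, such that
\begin{equation}\label{neg}
\cD\le-2c_1R^p|Z|^{-2}\qquad\text{if }|X|\ge\Theta Y .
\end{equation}

\emph{Step 3: the drift when $|X|\le\Theta Y$.} Now $|Z|\asymp Y$, $S\asymp1$ and $R\asymp\Upsilon$. On the ray that enters $\Psi_t(X_t)$ we have $|X+u|\ge s\ge Y$, so (\ref{h}) and (\ref{koebe}) give $|\partial_t\log P^{\,\sgn X}|\le C/Y^2$. Together with (\ref{der}) this shows that $|\cD|\le C\Upsilon^pS^2|Z|^{-2}$. By (\ref{flow}) and (\ref{neg}), there is a constant $C_3$ such that, for all values of $X/Y$,
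\begin{equation}\label{all}
\cD+C_3\frac d{dt}\Upsilon^p\le-2c_1R^p|Z|^{-2}.
\end{equation}

\emph{Step 4: jumps and moments.} Fix $n\ge2$. For a large constant $q$ put
\[
Q_t(\xi)=q+\Psi_t(\xi)+C_3\Upsilon_t^p+c_1A_t,\qquad Q_t=Q_t(X_t).
\]
The constants in the next two displays do not depend on $q$. Since $R\le C$, (\ref{der}) shows that for $|\xi-X|\le|Z|/2$ we have $Q_t(\xi)\le2Q_t$, and hence $|\partial_\xi^2Q_t(\xi)^n|\le CQ_t^{n-1}R^p|Z|^{-2}$. For the larger jumps, (\ref{glob}) gives $Q_t(X-v)\le CQ_t$, and (\ref{der}) gives $|\partial_\xi Q_t^n|\le CQ_t^n/|Z|$ at $\xi=X$. Thus
\[
\cJ(Q_t^n)(X)\le C\va(|Z|)Q_t^{n-1}R^p|Z|^{-2}+C\beta(|Z|)Q_t^n .
\]
The It\^o correction $4n(n-1)Q_t^{n-2}\Psi_t'(X)^2$ is at most $Cq^{-1}Q_t^{n-1}R^p|Z|^{-2}$. By (\ref{all}), the drift of $Q_t^n$ is at most
\[
Q_t^{n-1}\frac{R^p}{|Z|^2}\Big(-nc_1+\frac Cq+C\va(|Z|)\Big)+C\beta(|Z|)Q_t^n .
\]
Fix $q$ with $C/q\le c_1$. The first term is then negative for small $|Z|$, and at most $CQ_t^n$ otherwise. So $Q_t^ne^{-C(t+\Lambda_t)}$ is a positive local supermartingale up to $\sigma$. Its initial value is bounded, by (\ref{glob}). Hence $\bE[A_\sigma^ne^{-C\Lambda_\sigma}]\le C$. The Cauchy--Schwarz inequality and Lemma \ref{occ}(2) give $\bE A_\sigma^{n/2}\le C$.
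\end{proof}

\section{C\`adl\`ag curves}

Fix an integer $N\ge1+\sqrt T$ and take $M=20N$. We work on the event $\Omega_N=\{\sup_{t\le T}|U_t|\le N\}$, and consider
\begin{equation}\label{range}
t<T,\qquad|x|\le N,\qquad0<y\le1 .
\end{equation}
For dyadic $r\le1$, let $\Gamma_r$ be the set of $z\in\bH$ with $|z|\le M$ whose coordinates are multiples of $r/8$. It has $O(r^{-2})$ points.

Suppose that $\rho_t(x+iy)\ge r$. By (\ref{koebe}), $H_t$ contains the disc of radius $r/2$ about $f_t(x+iy)$. Choose a grid point $z$ within $r/8$ of the centre. By (\ref{move}), $|z|\le9N$ and $|Z_s|\le16N$ for $s\le t$. We conclude that
\begin{equation}\label{grid}
\rho_t(x+iy)\ge r\ \Longrightarrow\ \text{some }z\in\Gamma_r\text{ has }t<\sigma(z)\text{ and }d(g_t(z),x+iy)\le1 .
\end{equation}
For this $z$ we have $Y_t\le ey$, $|x_t-x|\le ey$ and $\Upsilon_t\ge e^{-4}r$.

\begin{proposition}\label{length}
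Let $\kappa\ge0$ and $0<\epsilon<1$. Almost surely on $\Omega_N$, throughout the range (\ref{range}),
\begin{equation}\label{len}
\int_0^y|f_t'(x+is)|\,ds\le C(\omega)\sup_{0<s\le y}\rho_t(x+is)^{1-\epsilon}.
\end{equation}
If $\kappa\ge8$, then also
\begin{equation}\label{rholog}
\rho_t(x+iy)\le C(\omega)(\log(2/y))^{-1/(4+2\epsilon)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $p\le\epsilon/2$ be small. We first show that almost surely
\begin{equation}\label{Agrid}
\max_{z\in\Gamma_r}A_\sigma(z)\le C(\omega)r^{-p}\qquad\text{for all dyadic }r\le1 .
\end{equation}
For $\kappa=8$ this follows from Proposition \ref{key} with $np>2$, Markov's inequality and the Borel--Cantelli lemma. For $\kappa\ne8$, Proposition \ref{tip} and (\ref{pde}) give
\[
R_t\le e^4\rho_t(U_t+i|Z_t|)\le C(\omega)|Z_t|^\alpha,\qquad t<\sigma,
\]
with a constant independent of $z$. So $A_\sigma\le C(\omega)\int_0^\sigma|Z_t|^{\alpha p-2}dt$. As $m_{\alpha p}\ne0$ for small $p$, we conclude in the same way from Lemma \ref{occ}(1).

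Fix $t$ and $x$. Let $E_r=\{s\in(0,1]:\rho_t(x+is)\ge r\}$, and let $|E_r|$ be its measure under $ds/s$. Take $r\le1$ dyadic, $y\in E_r$, and $z$ as in (\ref{grid}). For $s\ge ey$ we have $s\ge Y_t$ and $d(x+is,x_t+is)\le1$. By Lemma \ref{LA} and (\ref{Agrid}),
\[
r^p\,|E_r\cap[ey,1]|\le e^{4p}L_t(z)\le C(\omega)r^{-p}.
\]
Letting $y$ approach $\inf E_r$ gives $|E_r|\le C(\omega)r^{-2p}$. Since $E_r$ decreases in $r$ and $\rho_t(x+is)$ is bounded, this holds for all $r>0$. With $\rho^*=\sup_{s\le y}\rho_t(x+is)$, we get
\[
\int_0^y\rho_t(x+is)\frac{ds}s\le\int_0^{\rho^*}|E_r|\,dr\le C(\omega)(\rho^*)^{1-2p},
\]
which proves (\ref{len}).

Now let $\kappa\ge8$. Apply Lemma \ref{log} to each $z\in\Gamma_r$, with $e^{-5}r$ in place of $r$ and $\theta=r^{2+\epsilon}$. The sum of the probabilities is $O(r^\epsilon\log(2/r))$, which is summable over dyadic $r$. By (\ref{grid}), almost surely for all small dyadic $r$, the inequality $\rho_t(x+iy)\ge r$ implies $ey>e^{-5}r\exp(-r^{-4-2\epsilon})$. This gives (\ref{rholog}).
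\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work on the almost sure event where Propositions \ref{tip} and \ref{length} hold for all integers $T$, all large integers $N$ and all rational $\epsilon$.

(1) Fix $t$. By (\ref{move}), $f_t$ maps bounded sets to bounded sets, so $|f_t'|^2$ is integrable on bounded subsets of $\bH$. By the mean value inequality,
\[
\sup_{|x|\le N}\rho_t(x+iy)^2\le C\int_0^{2y}\!\!\int_{-N-1}^{N+1}|f_t'(x+is)|^2\,dx\,ds\longrightarrow0\qquad(y\downarrow0).
\]
By (\ref{len}), $f_t(x+iy)$ converges as $y\downarrow0$, locally uniformly in $x$. This proves (1).

(2) and (4). We have $|\hat f_t(iy)-\gamma(t)|\le\int_0^y\rho_t(U_t+is)\,ds/s$. So (4) follows from Proposition \ref{tip} if $\kappa\ne8$, and from (\ref{len}) and (\ref{rholog}) if $\kappa=8$. For each $y>0$, the function $t\mapsto f_t(U_t+iy)$ is c\`adl\`ag, with left limits $f_t(U_{t-}+iy)$. These functions converge to $\gamma$ locally uniformly, which gives (2).

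(3) The argument is a version of \cite[Theorem 4.1]{RS}. For $s\le t$ we have $\gamma(s)\in\partial H_s$, so $\gamma[0,t]$ does not meet the open set $H_t$. We claim that
\begin{equation}\label{bd}
z\in\bH\cap\partial H_t\ \Longrightarrow\ z=\gamma(\zeta(z)-).
\end{equation}
Let $s=\zeta(z)\in(0,t]$, and take $z_n\in H_t$ with $z_n\to z$. For $u<s$, let $r(u)$ be the larger of $\sqrt{s-u}$ and $\sup_{u\le u'<s}|U_{u'}-U_{s-}|$. By (\ref{move}), $|g_s(z_n)-g_u(z_n)|\le6r(u)$ and $|g_u(z)-U_{s-}|\le4r(u)$. Also $g_u(z_n)\to g_u(z)$. As $r(u)\to0$ when $u\uparrow s$, it follows that $g_s(z_n)\to U_{s-}$. By (1) and (2), $z=f_s(U_{s-})=\gamma(s-)$, and (\ref{bd}) is proved.

Thus the connected set $H_t$ is open and relatively closed in each of the two sets in (3), so it is a component of each. It is the only unbounded component, because $K_t$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}(3)]
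Let $z\in K_t$. As $s\uparrow\zeta(z)$, the point $g_s(z)$ stays bounded and $Y_s\to0$. By (\ref{rholog}) and (\ref{koebe}), $\dist(z,\partial H_s)\to0$. Hence $z\in\gamma[0,t]$ by (\ref{bd}). The reverse inclusion was shown above.
\end{proof}

\begin{remark}\label{sharp}
Let $U=\sqrt8B$ and suppose that $\sup_{t\le T}|\hat f_t(iy)-\gamma(t)|=O((\log(2/y))^{-a})$. Take $|t-s|\le\delta$ and $y=\delta^{1/10}$. By (\ref{pde}) and the $1/3$-H\"older continuity of $B$, we have $|\hat f_t(iy)-\hat f_s(iy)|=O(\delta^{1/5})$. So $\gamma$ has modulus of continuity $O((\log(2/\delta))^{-a})$. By \cite[Theorem 1.3]{KMS}, this almost surely fails for every $a>1/4$. Hence the exponent in Theorem \ref{main}(4) is optimal, and that statement reproves the upper bound in the theorem of \cite{KMS}.
\end{remark}

\section{Trees}

We first show that, for $\kappa<4$, the curve has a good chance of avoiding the real line.

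\begin{lemma}\label{avoid}
Let $\kappa<4$. There is $\delta>0$ such that, with probability at least $1/2$, neither $\gamma(t)$ nor $\gamma(t-)$ belongs to $\R\setminus\{0\}$ for any $t\in(0,\delta]$.
\end{lemma}

\begin{proof}
Solve (\ref{leq}) from a real point $x>0$, and put $X_t=g_t(x)-U_t$. Let $\tau$ be the first time that $|U_t-U_{t-}|>X_{t-}/2$. Let $\cL^*$ be the generator of $X$ with the term $G(X-v)-G(X)$ deleted for $|v|>X/2$. For $G\ge0$, the drift of $G(X_t)1_{\{t<\tau\}}$ is at most $\cL^*G$.

Take $a=1-\kappa/4$, so that $\kappa(1+a)<4$. As in Lemma \ref{jump},
\[
\cL^*X^{-a}=\Big(-\frac a2\big(4-\kappa(1+a)\big)+O(\va(X))\Big)X^{-a-2}\le C-cX^{-a-2}.
\]
In particular, $X$ almost surely stays away from $0$ on $[0,\tau\wedge1)$. As in Lemma \ref{occ}, compose $X^{-a}$ with a nondecreasing concave function that is the identity on $[0,\ell^{-a}]$ and is constant on $[2\ell^{-a},\infty)$. For $\ell\le1$ this gives
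\[
\bE\int_0^{\tau\wedge1}X_t^{-a-2}1_{\{X_t\ge\ell\}}dt\le C\ell^{-a},
\]
uniformly in $x$. So the expected time spent in $[\ell,2\ell]$ before $\tau\wedge1$ is at most $C\ell^2$. Summing over dyadic scales gives the same bound for $(0,\ell]$, for every $\ell>0$. By the compensation formula, for $\delta<1$,
\[
\bP\{\tau\le\delta\}=\int\bE\Big[\int_0^{\tau\wedge\delta}1_{\{X_t<2|v|\}}dt\Big]\nu(dv)\le\int\min\{\delta,Cv^2\}\,\nu(dv).
\]
For small $\delta$ this is at most $1/4$, for every $x>0$.

The event $\{\inf_{t\le\delta}X_t>0\}$ increases with $x$. So with probability at least $3/4$ it occurs for all $x>0$. The same holds on the negative axis. Hence, with probability at least $1/2$, for every real $x\ne0$ and $t\le\delta$ the map $g_t$ extends analytically to a neighbourhood of $x$, and $g_t(x)\notin\{U_t,U_{t-}\}$. But $\gamma(t)=x$ would force $g_t(x)=U_t$, and $\gamma(t-)=x$ would force $g_t(x)=U_{t-}$.
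\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}(1)]
\emph{Step 1: the hulls have zero area.} In Lemma \ref{back}, take $b\in(1/2,3/4]$ with $\kappa b<2$. Then $a\le2$ and $\lambda_0-1-2b=(2b-1)(1-\kappa b/2)>0$. Fix $\lambda\in(1+2b,\lambda_0)$ and $0<y<\eta_0\le1$.

On $\Omega_N$, every $z\in K_T$ with $\im z\ge\eta_0$ equals $\hat f_t(w)$ for some $t\le T$ and some $w=X+iy$ with $|X|\le M$. By (\ref{pde}), the locally Lipschitz map $(t,x)\mapsto f_t(x+iy)$ has Jacobian $2\rho_t(U_t+w)^2/(y|w|^2)$, where $w=x-U_t+iy$. In the notation of Lemma \ref{back}, $\rho_t(U_t+w)^2=\psi^2\eta^2\le C(\eta_0)\psi^a\eta^\lambda$ when $\eta\ge\eta_0$. The area formula gives
\[
\bE\big[1_{\Omega_N}\operatorname{area}(K_T\cap\{\im z\ge\eta_0\})\big]\le C(\eta_0)\,y^{\lambda-1-2b}\int_{-M}^M|X|^{2b-2}dX .
\]
Letting $y\to0$, we find that almost surely all the hulls have zero area.

Consequently $K_t\cup\R=\partial H_t=f_t(\R)$, and this set is arcwise connected. It contains no Jordan curve, since the inside of such a curve would lie in $K_t$. So it is a tree. By (\ref{bd}), $K_t=\bH\cap\{\gamma(s-):0<s\le t\}$.

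\emph{Step 2: the left limits lie in $\bH$.} For a finite stopping time $u$, let $\gamma^u$ be the curve driven by $U_{u+\cdot}-U_u$. It is a copy of $\gamma$ independent of $\cF_u$. The flow property and Theorem \ref{main}(1) give
\begin{equation}\label{restart}
\gamma(u+t)=\hat f_u(\gamma^u(t)),\qquad\gamma((u+t)-)=\hat f_u(\gamma^u(t-)).
\end{equation}
Let $\mathcal T$ be the set of $t>0$ at which $\gamma(t)$ or $\gamma(t-)$ is real. Put $u_n=1\wedge\inf\{t:\im\gamma(t)>1/n\}$. Since $K_t\ne\emptyset$ for $t>0$, we have $u_n\to0$, and $\gamma(u_n)\in\bH$ for large $n$. With probability at least $1/2$, the event of Lemma \ref{avoid} occurs for infinitely many of the curves $\gamma^{u_n}$. In that case $\mathcal T\cap(0,\delta]=\emptyset$, by (\ref{restart}). Using (\ref{restart}) again, for every stopping time $u$,
\begin{equation}\label{half}
\bP\{\mathcal T\cap(u,u+\delta]=\emptyset\mid\cF_u\}\ge1/2\qquad\text{on }\{u<\infty\}.
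\end{equation}
Define $\tau_0=0$ and $\tau_{n+1}=\inf(\mathcal T\cap(\tau_n,\infty))$. By (\ref{half}), $\tau_n\to\infty$. So $\mathcal T$ is locally finite.

For a rational $q>0$, let $s_n=\inf\{t>q:\im\gamma(t)<1/n\}$ and $s_\infty=\lim s_n$. If $s_\infty$ is finite, it belongs to $\mathcal T$. Let
\[
E_n=\{s_n<s_\infty<s_n+\delta\},\qquad E=\{s_n<s_\infty<\infty\text{ for all }n\}.
\]
Then $1_{E_n}\to1_E$, and $E\in\bigvee_n\cF_{s_n}$. By dominated convergence for conditional expectations, $\bP(E_n\mid\cF_{s_n})\to1_E$. By (\ref{half}), $\bP(E_n\mid\cF_{s_n})\le1/2$. Hence $\bP(E)=0$.

If $\gamma(t-)$ were real for some $t>0$, then $E$ would occur for any rational $q\in(0,t)$ with $\mathcal T\cap[q,t)=\emptyset$. So almost surely $\gamma(t-)\in\bH$ for all $t>0$.

\emph{Step 3: injectivity.} Apply Step 2 to $\gamma^q$ for all rational $q>0$. If $0<s<q<t$, then $\gamma(t-)\in H_q$ by (\ref{restart}), while $\gamma(s-)\notin H_q$.
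\end{proof}

Finally we give the example at $\kappa=4$. Its small jumps add enough variance at every scale to close loops.

\begin{proof}[Proof of Theorem \ref{shape}(2)]
Take $\kappa=4$, $\mu=0$ and
\[
\nu(dv)=|v|^{-3}(\log(1/|v|))^{-3/2}1_{\{0<|v|<e^{-3}\}}\,dv .
\]
Let $|Z|\le\ell_0$, where $\ell_0<e^{-3}$ is small, and write $l=\log(1/|Z|)$. Then
\[
\int_{|v|\le|Z|/2}v^2\nu(dv)\asymp l^{-1/2},\qquad \nu\{|v|>|Z|/2\}\le2\beta(|Z|)\le Cl^{-3/2}|Z|^{-2}.
\]
Since $\kappa=4$, we have $\cL_0\log|Z|=0$.

First consider $\sqrt S$. We have $\cL_0\sqrt S=\sqrt S\,|Z|^{-2}(-1+\frac12(1-S^2))\le-\frac12\sqrt S\,|Z|^{-2}$. Jumps with $|v|\le|Z|/2$ contribute $O(l^{-1/2}\sqrt S|Z|^{-2})$ to $\cJ\sqrt S$. A jump $v$ multiplies $\sqrt S$ by $(|Z|/|Z-v|)^{1/2}$. This factor is at most $1$ for $|v|>2|Z|$. Its integral over $|Z|/2<|v|\le2|Z|$ is $O(|Z|)$, and there the density of $\nu$ is $O(l^{-3/2}|Z|^{-3})$. So jumps with $|v|>|Z|/2$ contribute $O(l^{-3/2}\sqrt S|Z|^{-2})$, and
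\[
\cL\sqrt S\le-\tfrac14\sqrt S\,|Z|^{-2}.
\]

Next let $G(\ell)=1/\log(1/\ell)$, which is increasing and concave on $(0,e^{-2}]$. We have $\cL_0G(|Z|)\le4l^{-3}|Z|^{-2}$. By concavity, jumps with $|v|>|Z|/2$ contribute at most $2|Z|G'(|Z|)\beta(|Z|)\le Cl^{-7/2}|Z|^{-2}$ to $\cJ G(|Z|)$. For the other jumps, with $\ell=|\xi+iY|$,
\[
\partial_\xi^2G(\ell)=\frac1{\ell^2\log^2(1/\ell)}\Big(\Big(\frac2{\log(1/\ell)}-1\Big)\frac{\xi^2}{\ell^2}+\frac{Y^2}{\ell^2}\Big).
\]
For $|\xi-X|\le|Z|/2$ this is $O(l^{-2}|Z|^{-2})$, and it is at most $-cl^{-2}|Z|^{-2}$ if $S\le1/10$. So $\cL G(|Z|)\le Cl^{-2}|Z|^{-2}$ always, and $\cL G(|Z|)\le-cl^{-5/2}|Z|^{-2}$ if $S\le1/10$.

Put $\Phi=G(|Z|)+\sqrt S$. For small $\ell_0$ the two estimates give
\[
\cL\Phi\le-1-\tfrac18\sqrt S\,|Z|^{-2}\qquad\text{for }|Z|\le\ell_0 .
\]
Choose $z\in\bH$ with $|z|<\ell_0$ and $\Phi(z)<G(\ell_0)$. By optional stopping, with positive probability $|Z_t|\le\ell_0$ for all $t<\zeta=\zeta(z)$. Almost surely on that event, $\zeta<\infty$ and $\int_0^\zeta\sqrt S\,|Z|^{-2}dt<\infty$. By (\ref{flow}), $\inf_{t<\zeta}\Upsilon_t>0$. So a fixed disc about $z$ lies in $H_t$ for all $t<\zeta$, and therefore $z\ne\gamma(\zeta-)$. By (\ref{bd}), $z\in K_\zeta\setminus\partial H_\zeta$, that is, $z$ is an interior point of $K_\zeta$.
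\end{proof}

\end{document}
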